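\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\EE}{\mathcal E}
\newcommand{\SL}{\mathrm{SL}(2,\R)}
\newcommand{\SO}{\mathrm{SO}(2,\R)}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\hN}{\widehat N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Exact rates of mixing for the Teichm\"uller flow}
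\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute infinitely many exponents of decay of correlations for the Teichm\"uller flow, in every component of every stratum of Abelian differentials of genus at least two. They are the numbers $m-\Lambda(m)$, for $m$ even, where $\Lambda$ is the moment Lyapunov exponent of the Kontsevich--Zorich cocycle, and they increase strictly to $1$. Hence the foliated Laplacian has infinitely many eigenvalues in $(0,1/4)$, which disproves a conjecture of Yoccoz. It also follows that the spectral gap is not uniform in the genus. The proof applies to all affine invariant manifolds of rank at least two.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

Let $\CC^{(1)}$ be the set of area one surfaces in a connected component of a stratum of Abelian differentials of genus $g$. It carries an action of $\SL$, which preserves the probability measure $\nu$ of Masur \cite{M1} and Veech \cite{V}. The Teichm\"uller flow is the action of $g_t=\mathrm{diag}(e^t,e^{-t})$. Avila, Gou\"ezel and Yoccoz \cite{AGY} proved that the correlations
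\[
\rho_{f,h}(t)=\int f\cdot h\circ g_t\dd\nu
\]
of H\"older observables of zero average are $O(e^{-\delta t})$, for some unspecified $\delta>0$. We ask which exponents $\delta$ actually occur.

The question has a spectral form. Let $\Delta\geq0$ be the Laplacian along the hyperbolic leaves (of curvature $-1$) of $\SO\backslash\CC^{(1)}$. An eigenvalue $\delta(2-\delta)/4$, with $0<\delta<1$, gives rise to correlations of order $e^{-\delta t}$. The spectrum in $[1/4,\infty)$ only contributes $O(te^{-t})$ \cite{Rt}. For the modular surface there is no eigenvalue in $(0,1/4)$.

Let $\Lambda(p)$ be the exponential growth rate of the $p$-th moment of the norm of the Kontsevich--Zorich cocycle, restricted to the symplectic complement of the tautological plane. Put $\delta(p)=p-\Lambda(p)$.

\begin{mainthm}
Let $\CC^{(1)}$ be any component of any stratum of genus $g\geq2$. The numbers $\delta(2),\delta(4),\delta(6),\dots$ belong to $(0,1)$ and increase strictly to $1$. For every even $m\geq 2$, the number $\delta(m)(2-\delta(m))/4$ is an eigenvalue of $\Delta$, and there is a smooth compactly supported observable $f$ of zero average such that
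\[
\rho_{f,f}(t)\sim e^{-\delta(m)t}\qquad(t\to+\infty).
\]
\end{mainthm}

Section \ref{s:statements} gives the full statements, which cover every affine invariant manifold of rank at least two. They also identify a class of observables for which $\delta(m)$ is the optimal rate of mixing (Theorem \ref{t:rate}).

The theorem of \cite{AGY} was extended to quadratic differentials by Avila and Resende \cite{AR}. Avila and Gou\"ezel \cite{AG} then showed, for all affine measures, that the spectrum of $\Delta$ in $[0,1/4-\epsilon]$ consists of finitely many eigenvalues, for every $\epsilon>0$. They left open whether eigenvalues can accumulate at $1/4$, and whether a Masur--Veech measure has any eigenvalue in $(0,1/4)$. Yoccoz conjectured that it has none, even in congruence covers. This conjecture is stated by Magee \cite{Mg}, who proved that the gap is uniform in the covers of level prime to a fixed integer. Small eigenvalues were previously known for certain Teichm\"uller curves \cite{AG,MW}. Since eigenfunctions lift to finite covers, the Main Theorem settles these questions.

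\begin{cor}\label{c:yoccoz}
Yoccoz's conjecture is false for every component of every stratum of genus $g\geq2$, and for each of its congruence covers. The representation of $\SL$ on $L^2(\nu)$ contains infinitely many inequivalent complementary series, and the corresponding eigenvalues accumulate at $1/4$.
\end{cor}

\begin{cor}\label{c:genus}
The first positive eigenvalue of $\Delta$ is at most $1-\theta_2$, where $\theta_2$ is the second Kontsevich--Zorich exponent of $\CC^{(1)}$. It tends to $0$ along the hyperelliptic components as $g\to\infty$. In particular the rate of mixing in \cite{AGY} cannot be taken independent of the genus.
\end{cor}

\begin{cor}\label{c:curves}
For every $k$, all but finitely many Teichm\"uller curves in the stratum $\mathcal H(2)$ have at least $k$ eigenvalues in $(0,1/4)$.
\end{cor}

The proof has an analytic half and a geometric half. In the first, we differentiate a correlation $m$ times along the unstable leaves and $m$ times along the stable ones. The area form couples these directions, and the leading term that survives is the $m$-th power of a matrix coefficient of the cocycle, multiplied by $e^{-mt}$. For even $m$ this term is positive, so it forces a singularity of the Laplace transform at $-\delta(m)$. The link between resonances and symmetric tensors is familiar from the work of Dyatlov, Faure and Guillarmou on hyperbolic manifolds \cite{DFG}. For a single pseudo-Anosov map, resonances were related to the action on cohomology by Faure, Gou\"ezel and Lanneau \cite{FGL}; see also \cite{F2}.

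In the second half we prove that $\delta(m)<1$, so that this singularity has to come from a small eigenvalue. A geodesic follows a cylinder into the cusp and back in time $t$ with probability about $e^{-t}$, and the cocycle then has norm about $e^t$. Such excursions give $\Lambda(p)\geq p-1$, and concatenating them makes the inequality strict. This last step is modeled on the gap argument of Dal'Bo, Otal and Peign\'e for critical exponents \cite{DOP}. The upper bounds we need combine the recurrence estimates of Eskin--Masur \cite{EM} and Athreya \cite{At} with Forni's bound on the Hodge norm \cite{F1}, in the spirit of \cite{AF}.

\begin{rem}
We do not claim to have found all the eigenvalues in $(0,1/4)$. In particular, we prove that the best rate of mixing for arbitrary smooth observables is at most $\delta(2)$, but not that it equals $\delta(2)$. Some assumption on the rank is necessary, since a Teichm\"uller curve has only finitely many eigenvalues in $(0,1/4)$.
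\end{rem}

\section{Statements of the results}\label{s:statements}

\subsection{Affine invariant manifolds}

Fix a compact oriented surface $M$, a non-empty finite set $\Sigma\subset M$ and a type of singularities, and consider the corresponding Teichm\"uller space of translation structures. The period map $\Theta(\omega)=(x,y)$ records the classes of $\Re\omega$ and $\Im\omega$ in $H^1(M,\Sigma;\R)$. It is a local homeomorphism. Let $\pi$ be the projection to $H^1(M;\R)$, and let $\Omega(v,v')$ be the cup product of $\pi v$ and $\pi v'$. The area of $\omega$ is $a=\Omega(x,y)$. Matrices act linearly on the pair $(x,y)$, and we write
\[
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad
\tilde u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\]

Let $\nu$ be an ergodic $\SL$-invariant probability measure on the area one locus of a stratum. By \cite{EMi} it has the following description. There are a subspace $V\subset H^1(M,\Sigma;\R)$, of dimension $d$, and a connected component $\tM$ of $\Theta^{-1}(V\times V)$. The stabilizer $\Gamma$ of $\tM$ in the modular group acts properly discontinuously. The quotient $\MM=\Gamma\backslash\tM$ maps properly to the stratum, and injectively outside a null set. The Lebesgue measure of $V\times V$ descends to $\MM$, where it is a multiple of $\nu\otimes a^{d-1}\dd a$. We view $\nu$ as a measure on the area one locus $\MM^{(1)}$, and we allow $\Gamma$ to be replaced by a subgroup of finite index.

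An element $\gamma\in\Gamma$ acts on periods by $(x,y)\mapsto(A_\gamma x,A_\gamma y)$, where $A_\gamma\in\mathrm{GL}(V)$ preserves $\Omega$ and the volume. The space $\pi V$ is symplectic \cite{AEM}, and half its dimension is the \emph{rank} of $\MM$. A component of a stratum has rank $g$. \emph{From now on the rank is at least two.}

\subsection{Moment Lyapunov exponents}

For $\omega\in\tM$ let
\[
E_\omega=\{v\in V:\Omega(v,x)=\Omega(v,y)=0\},\qquad H_\omega=\pi E_\omega\neq0 .
\]
These spaces are constant along $\SL$-orbits. On $\tM$ the Kontsevich--Zorich cocycle is the identity, and only the norms vary. We use two families of norms. Both are continuous, $\Gamma$-equivariant and invariant under rotations.

The first is the norm of \cite[\S2.2.2]{AGY} on $V$. It is given by $|v|_\omega=\sup|v(c)|/|\int_c\omega|$, where $c$ runs over the saddle connections. By its definition,
\begin{equation}\label{e:agy}
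\|G\|^{-1}|v|_\omega\leq|v|_{G\omega}\leq\|G\|\,|v|_\omega\qquad(G\in\SL).
\end{equation}
The second is the Hodge norm $\|\cdot\|_\omega$ on $H_\omega$. By \cite[\S2]{F1}, there is a continuous function $\beta:\MM^{(1)}\to[0,1)$ such that
\begin{equation}\label{e:forni}
\Bigl|\frac{\mathrm d}{\mathrm dt}\log\|v\|_{g_t\omega}\Bigr|\leq\beta(g_t\omega)\qquad(v\in H_\omega\setminus\{0\}).
\end{equation}
In particular the Hodge norm also satisfies \eqref{e:agy}.

Let $N_t(\omega)$ be the least $N$ such that $N^{-1}\leq\|v\|_{g_t\omega}/\|v\|_\omega\leq N$ for all non-zero $v\in H_\omega$. Define $\hN_t(\omega)$ in the same way, using $|\cdot|$ on $E_\omega$. Both lie in $[1,e^{|t|}]$. For $p\geq0$ set
\[
\Lambda(p)=\limsup_{t\to+\infty}\frac1t\log\int N_t^p\dd\nu,\qquad\delta(p)=p-\Lambda(p).
\]
The map $\omega\mapsto wg_t\omega$ preserves $\nu$ and exchanges the time $t$ cocycle with its inverse. We call it \emph{time reversal}. It shows that $\Lambda$ is unchanged if $N_t$ is replaced by the operator norm of the cocycle.

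\begin{thm}\label{t:moments}
The function $\delta$ is concave and strictly increasing on $[0,\infty)$, with $\delta(0)=0$ and $\lim_{p\to\infty}\delta(p)=1$.
\end{thm}

\subsection{Decay of correlations}

The strong unstable leaf of $(x,y)$ is locally the affine space $\{(x+v,y):v\in y^\perp\}$, where $y^\perp=\{v\in V:\Omega(v,y)=0\}=\R y\oplus E_\omega$. Let $D_u^mf$ be the $m$-th derivative of a function $f$ along these affine leaves. If $T$ is a smooth compactly supported section of $\mathrm{Sym}^m(y^\perp)$, its $m$-th \emph{divergence} is the function defined by
\[
\int f\cdot\dv^mT\dd\nu=\int\langle D^m_uf,T\rangle\dd\nu\qquad\text{for all smooth }f.
\]
It is smooth and compactly supported, and it has zero average. On the orbifold $\MM^{(1)}$, smooth objects are understood as $\Gamma$-equivariant smooth objects upstairs.

\begin{thm}\label{t:rate}
Let $m\geq2$ be even. If $\delta<\delta(m)$, then for every compact $K\subset\MM^{(1)}$ there is $C>0$ such that
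\begin{equation}\label{e:rate}
|\rho_{f,\dv^mT}(t)|\leq C\|f\|_{C^m}\|T\|_{C^0}\,e^{-\delta t}
\end{equation}
for all $t\geq0$ and all smooth $f$ and $T$ supported in $K$. If $\delta>\delta(m)$, this statement is false.
\end{thm}

\begin{thm}\label{t:eigen}
Let $m\geq2$ be even. Then $\lambda(m)=\delta(m)(2-\delta(m))/4$ is an eigenvalue of $\Delta$ on $L^2(\SO\backslash\MM^{(1)},\nu)$. There is an $\SO$-invariant $f\in C_c^\infty(\MM^{(1)})$ of zero average such that $\rho_{f,f}(t)\sim e^{-\delta(m)t}$.
\end{thm}

The Main Theorem and Corollary \ref{c:yoccoz} follow from Theorems \ref{t:moments} and \ref{t:eigen}.

\begin{proof}[Proof of Corollary \ref{c:genus}]
For a stratum, $\theta_2$ is the top Lyapunov exponent on $H$. Jensen's inequality gives $\Lambda(2)\geq2\theta_2$, so $\lambda(2)\leq\delta(2)/2\leq1-\theta_2$. Along the hyperelliptic components $\theta_2\to1$, by the work of Yu \cite{Yu} and Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}.
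\end{proof}

\begin{proof}[Proof of Corollary \ref{c:curves}]
In $\mathcal H(2)$ the map $\pi$ is injective, so every proper affine invariant submanifold is a closed orbit. By \cite[Theorem 2.3]{EMM}, the measures $\nu_n$ of any sequence of distinct closed orbits therefore converge weakly to the Masur--Veech measure $\nu$.

Fix an even $m$ and $\epsilon>0$. Approximate an eigenfunction for $\lambda(m)$ in $L^2(\nu)$ by a continuous compactly supported function. Then convolve with a smooth bi-$\SO$-invariant bump function on $\SL$. We obtain an $\SO$-invariant $f$ such that $f$ and $\Delta f$ are continuous and compactly supported, and $\|(\Delta-\lambda(m))f\|<\epsilon\|f\|$ in $L^2(\nu)$. The same inequality holds in $L^2(\nu_n)$ for large $n$. So the $n$-th curve has spectrum within $\epsilon$ of $\lambda(m)$. Apply this to $m=2,4,\dots,2k$, with $\epsilon$ small.
\end{proof}

\section{The flow in period coordinates}

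Fix a Euclidean norm $|\cdot|$ on $V$, and write $\|A\|$ for operator norms. The symbols $\lesssim$ and $\asymp$ hide constants that may depend on the compact sets and test functions in use, but not on $\gamma$ or $t$.

\subsection{Boxes}

A \emph{chart} is an open set $U\subset\tM$, invariant under positive diagonal matrices, which $\Theta$ maps homeomorphically onto a product $\XX\times\YY$ of open convex cones. It is a \emph{box} if the slice $U^\circ=U\cap\{|x|=1,\ a=1\}$ has compact closure contained in some chart $U^+$. In a box, $\Omega(x,y)\asymp|x||y|$. Every point lies in a box with arbitrarily thin cones: extend a local inverse of $\Theta$ by the diagonal action.

\begin{lem}\label{l:glue}
Let $U,U'$ be charts. If $U\cap\gamma^{-1}U'$ is non-empty, its image under $\Theta$ is the whole set $(\XX\cap A_\gamma^{-1}\XX')\times(\YY\cap A_\gamma^{-1}\YY')$.
\end{lem}

\begin{proof}
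This set is convex. The charts $U$ and $\gamma^{-1}U'$ give two continuous sections of the local homeomorphism $\Theta$ over it. They agree at one point, hence everywhere.
\end{proof}

Let $\pi A$ be the map induced by $A$ on $\pi V$. For $A=A_\gamma$ put
\[
n_\gamma=\frac{\|{\wedge^2}\pi A\|}{\|A\|},\qquad
\hat n_\gamma=\frac{\max(\|{\wedge^2}A\|,\|{\wedge^2}A^{-1}\|)}{\|A\|}.
\]

\begin{lem}\label{l:norms}
If $\omega$ and $\gamma g_t\omega$ lie in a fixed compact subset of $\tM$, then $\|A_\gamma^{\pm1}\|\asymp e^{|t|}$, $n_\gamma\asymp N_t(\omega)$ and $\hat n_\gamma\asymp\hN_t(\omega)$.
\end{lem}

\begin{proof}
The splitting $V=\R x\oplus\R y\oplus E_\omega$ has angles bounded below, and $A_\gamma$ maps it to the splitting at $\gamma g_t\omega$. It multiplies the lengths of $x$ and $y$ by about $e^{-t}$ and $e^t$. On $E_\omega$ it acts as the cocycle, whose singular values lie between $C^{-1}e^{-|t|}$ and $Ce^{|t|}$ by \eqref{e:agy}. So the largest singular value of $A_\gamma^{\pm1}$ is comparable to $e^{|t|}$, and the second largest to the norm of its restriction to $E$. The same holds for $\pi A_\gamma$ and $H$. On $H$ the map is symplectic, so it and its inverse have comparable norms.
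\end{proof}

\subsection{Poincar\'e series}

Let $U,U'$ be boxes. If $\omega\in U^\circ\cap\gamma^{-1}U'$, then $\gamma g_t\omega\in U'^\circ$ for $t=-\log|A_\gamma x|$. Let $\Gamma(U,U')$ be the set of $\gamma$ for which $U^\circ\cap\gamma^{-1}U'$ is non-empty and $t>0$ throughout this set. The set is connected by Lemma \ref{l:glue}. By proper discontinuity, for each $C$ only finitely many $\gamma$ have $|t|\leq C$ at some point. For all other $\gamma$, either $t>C$ throughout or $t<-C$ throughout.

\begin{lem}\label{l:series}
Let $p\geq0$. Suppose that $\int_{K\cap g_{-t}K}N_t^p\dd\nu=O(e^{z_0t})$ for every compact $K\subset\MM^{(1)}$. Then
\[
\sum_{\gamma\in\Gamma(U,U')}n_\gamma^p\,\|A_\gamma\|^{-d-z}<\infty\qquad\text{for }z>z_0 .
\]
The same statement holds with $\hN_t$ and $\hat n_\gamma$.
\end{lem}

\begin{proof}
For each $\gamma$ choose $(x,y)\in U^\circ\cap\gamma^{-1}U'$, with time $t_\gamma$. Fix a small $\epsilon>0$. Consider the points of $U^+$ with periods $(x+e^{-t_\gamma}A_\gamma^{-1}\xi,\ y+\eta)$, where $|\xi|,|\eta|<\epsilon$. They form a set of Lebesgue measure $\asymp e^{-dt_\gamma}\asymp\|A_\gamma\|^{-d}$. Since $e^{-t_\gamma}A_\gamma^{\pm1}$ is bounded, Lemma \ref{l:glue} applied to $U^+$ and $U'^+$ shows that these points, and their images under $\gamma g_t$ for $t\in[t_\gamma,t_\gamma+1]$, lie in a fixed compact subset of $\tM$. So $N_t\asymp n_\gamma$ there. By proper discontinuity, each pair $(\omega,t)\in\MM\times\R$ arises boundedly many times in this way. Thus the series is $\lesssim\int_0^\infty e^{-zt}\int_{K\cap g_{-t}K}N_t^p\dd\nu\dd t$ for some compact $K$. The proof for $\hN_t$ is the same.
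\end{proof}

\section{Reduction to moment estimates}\label{s:reduction}

\subsection{The estimates}

The next two propositions are proved in Sections \ref{s:recurrence} and \ref{s:excursions} respectively.

\begin{prop}\label{p:upper}
Let $p\geq1$.
\begin{enumerate}
\item For every compact $K\subset\MM^{(1)}$,
\[
\limsup_{t\to+\infty}\frac1t\log\int_{K\cap g_{-t}K}\hN_t^p\dd\nu\leq\max(\Lambda(p),p-1).
\]
\item If $\Lambda(p)>p-1$, there is a compact $K$ such that
\[
\limsup_{t\to+\infty}\frac1t\log\int_{K\cap g_{-t}K}N_t^p\dd\nu=\Lambda(p).
\]
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(3)] $\liminf_{p\to\infty}\delta(p)\geq1$.
\end{enumerate}
\end{prop}

\begin{prop}\label{p:lower}
For every $p\geq1$ we have $\Lambda(p)>p-1$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:moments}]
The function $\delta$ is concave by H\"older's inequality, and non-decreasing because $N_t\leq e^t$. By the two propositions it is smaller than $1$ and tends to $1$. If it were constant on an interval, it would be constant from there on by concavity, which is impossible.
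\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:rate}]
We have
\[
\rho_{f,\dv^mT}(t)=\int\langle D_u^m(f\circ g_{-t}),T\rangle\dd\nu .
\]
If $\omega$ and $g_t\omega$ lie in $K$, the derivative of $g_{-t}$ at $g_t\omega$ along $\R y\oplus E$ has norm $\lesssim e^{-t}\hN_t(\omega)$. Since $g_{-t}$ is affine on leaves, the integral is $\lesssim\|f\|_{C^m}\|T\|_{C^0}e^{-mt}\int_{K\cap g_{-t}K}\hN_t^m\dd\nu$. Now apply Propositions \ref{p:upper}(1) and \ref{p:lower}.
\end{proof}

Put $b_\gamma=\hat n_\gamma/\|A_\gamma\|$. By the two propositions and Lemma \ref{l:series}, for $p\geq1$,
\begin{equation}\label{e:conv}
\sum_{\gamma\in\Gamma(U,U')}b_\gamma^p\,\|A_\gamma\|^{-d-z}<\infty\qquad\text{for }z>-\delta(p).
\end{equation}

\subsection{Laplace transforms}

Fix an even $m\geq2$. It is convenient to allow all areas. We define $\dv^m$ and $\rho_{f,h}$ on $\MM$ using Lebesgue measure. This amounts to working on each level set of the area and then integrating over the area. Let $\hat\rho_{f,h}(z)=\int_0^\infty e^{-zt}\rho_{f,h}(t)\dd t$. The rest of this section is devoted to the following statement.

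\begin{prop}\label{p:pole}
There are smooth compactly supported $f$ and $T$ on $\MM$ such that $\hat\rho_{f,\dv^mT}$, which is holomorphic for $\Re z>-\delta(m)$, has no holomorphic extension to a neighborhood of $-\delta(m)$.
\end{prop}

This gives the second half of Theorem \ref{t:rate}. Indeed, if \eqref{e:rate} held for some $\delta>\delta(m)$ and all $K$, integration over the area would make $\hat\rho_{f,\dv^mT}$ holomorphic for $\Re z>-\delta$. Theorem \ref{t:eigen} is deduced from Proposition \ref{p:pole} in Appendix \ref{s:appendix}.

Let $U,U'$ be boxes. We use two kinds of smooth real functions. The functions $\phi(x,y)$ are homogeneous of degree $0$ in $x$, and their support meets $\{|x|=1\}$ in a compact subset of $\XX\times\YY$. The functions $\psi(x,y)$ are homogeneous of degree $0$ in $y$, and their support meets $\{|y|=1\}$ in a compact subset of $\XX'\times\YY'$. Fix a non-negative $\chi\in C_c^\infty(0,\infty)$ with $\chi(1)>0$. For $v\in V$ define
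\[
\bar v=v-\frac{\Omega(v,y)}{a}\,x\in y^\perp .
\]
Given $e'\in V$, let $f_\phi=\chi(a)\phi$ on $U$ and $T=\chi(a)\psi\,(\overline{e'})^{\otimes m}$ on $U'$. Both are compactly supported. We push them down to $\MM$ by summing over $\Gamma$, and write $\rho_\phi=\rho_{f_\phi,\dv^mT}$.

Up to a constant factor, which we ignore, $\rho_\phi(t)$ is the sum over $\gamma$ of
\[
\int_{U'}\langle D_u^m(f_\phi\circ(\gamma g_t)^{-1}),T\rangle .
\]
By Lemma \ref{l:glue}, the term of any $\gamma$ with $U\cap\gamma^{-1}U'\neq\emptyset$ can be computed in linear coordinates. Write $A=A_\gamma$ and $v=A^{-1}e'$, and parametrize the points of $U'$ as $(Ax,e^{-t}Ay)$. The term becomes
\[
e^{-dt}\iint\chi(e^{-t}a)^2\,\psi(Ax,Ay)\,D_x^m\phi(\bar v^{\otimes m})\dd x\dd y,\qquad a=\Omega(x,y).
\]
Here we used the homogeneity of $\phi$ and $\psi$, and the fact that $a$ is constant in the direction $\bar v$. Put $s=d+z$ and $\tilde\chi(s)=\int_0^\infty r^{s-1}\chi(r)^2\dd r$. Then $\int_\R e^{-st}\chi(e^{-t}a)^2\dd t=\tilde\chi(s)a^{-s}$. Hence, for large $\Re z$,
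\begin{equation}\label{e:laplace}
\hat\rho_\phi(z)=\tilde\chi(s)\sum_{\gamma\in\Gamma(U,U')}I_\gamma(\phi,s)+\text{an entire function},
\end{equation}
where
\[
I_\gamma(\phi,s)=\iint a^{-s}\,\psi(Ax,Ay)\,D^m_x\phi(\bar v^{\otimes m})\dd x\dd y .
\]
The entire function accounts for the finitely many $\gamma$ that contribute at times near $0$. The series converges absolutely, by \eqref{e:conv} and the bounds in the next proof.

\subsection{The positive term}

Fix $e\in V$, and let $\partial_e$ be the derivative in the variable $y$ along $e$. Put $\sigma=s+m-1$, and define
\[
\phi_s=a^\sigma\partial_e^m(a^{-\sigma}\phi),\qquad
\zeta=\frac{\Omega(\bar v,e)}{a},\qquad
P_\gamma(s)=\iint a^{-s}\zeta^m\,\phi(x,y)\,\psi(Ax,Ay)\dd x\dd y .
\]
By Leibniz's rule, $\phi_s=\sum_jq_j(s)\phi^{(j)}$ is a finite sum, where the $q_j$ are polynomials and the $\phi^{(j)}$ are fixed functions of the same kind as $\phi$. We extend $I_\gamma$ to $\phi_s$ by linearity.

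\begin{lem}\label{l:key}
Let $c_m(s)=m!\,\sigma(\sigma+1)\cdots(\sigma+m-1)$. For $\gamma\in\Gamma(U,U')$, locally uniformly in $s$, we have $P_\gamma(s)=O(b_\gamma^m\|A\|^{-\Re s})$ and
\[
I_\gamma(\phi_s,s)=c_m(s)P_\gamma(s)+O\bigl(b_\gamma^{m+1}\|A\|^{-\Re s}\bigr).
\]
\end{lem}

\begin{proof}
In both integrals, $y$ ranges over a fixed compact set $Y\subset\YY$. The variable $x$ lies in $\XX$, and $Ax$ lies in a fixed compact subset of $\XX'$. So $x$ ranges over a set of bounded volume, and $a\asymp|x|\asymp\|A\|$ by Lemma \ref{l:norms}.

We have $|v\wedge x|\lesssim\|{\wedge^2}A^{-1}\|\leq b_\gamma\|A\|^2$. Since $\bar v$ only depends on $v$ modulo $x$, it follows that $|\bar v|\lesssim b_\gamma|x|$. Therefore $\zeta=O(b_\gamma)$ and $D_x^m\phi_s(\bar v^{\otimes m})=O(b_\gamma^m)$. This proves the first claim.

Fix $y_1\in Y$. For $y\in Y$ we have $\Omega(Ax,Ay)=a\asymp\|A\|$. So $|Ay|\asymp\|A\|$, and the unit vectors $Ay/|Ay|$ all satisfy $\Omega(Ax,\cdot)\gtrsim1$. Moreover $|Ay\wedge Ay_1|\lesssim b_\gamma\|A\|^2$. Hence the unit vectors along $Ay$ and $Ay_1$ are at distance $O(b_\gamma)$, and
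\[
\psi(Ax,Ay)=\psi(Ax,Ay_1)+O(b_\gamma).
\]
Up to the stated error we may thus replace $\psi(Ax,Ay)$ by $\psi(Ax,Ay_1)$ in both integrals. It remains to prove, for fixed $x$, the identity
\begin{equation}\label{e:identity}
\int a^{-s}D^m_x\phi_s(\bar v^{\otimes m})\dd y=c_m(s)\int a^{-s}\zeta^m\phi\dd y .
\end{equation}

The function $a^{m-1}\phi_s$ is homogeneous of degree $m-1$ in $x$. By Euler's relation, its $m$-th derivative vanishes as soon as one of its arguments is $x$. Writing $\partial_v$ for the derivative in $x$ along the constant vector $v$, we get
\[
a^{m-1}D_x^m\phi_s(\bar v^{\otimes m})=D_x^m(a^{m-1}\phi_s)(\bar v^{\otimes m})=\partial_v^m(a^{m-1}\phi_s).
\]
Let $L=\partial_va=\Omega(v,y)$. The left side of \eqref{e:identity} is then
\begin{multline*}
\int a^{-\sigma}\partial_v^m\bigl[a^{\sigma+m-1}\partial_e^m(a^{-\sigma}\phi)\bigr]\dd y\\
=\sum_{i=0}^m\binom mi\prod_{j=1}^{i}(\sigma+m-j)\int L^ia^{m-1-i}\,\partial_e^m\partial_v^{m-i}(a^{-\sigma}\phi)\dd y .
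\end{multline*}
For $i<m$, the factor $L^ia^{m-1-i}$ is a polynomial of degree $m-1$ in $y$. These terms vanish after $m$ integrations by parts. For $i=m$, note that $L$ and $a$ are linear in $y$. Dividing $L^m$ by $a$ along the direction $e$, and using that $m$ is even, we find
\[
\partial_e^m(L^m/a)=m!\,\frac{(a\,\partial_eL-L\,\partial_ea)^m}{a^{m+1}}=m!\,\zeta^ma^{m-1}.
\]
Integrating by parts $m$ times in the last term now gives \eqref{e:identity}.
\end{proof}

\begin{lem}\label{l:abscissa}
One can choose $U,U',e,e'$ and $\phi,\psi\geq0$ so that the series $P(s)=\sum_{\gamma\in\Gamma(U,U')}P_\gamma(s)$ has abscissa of convergence $s_0=d-\delta(m)$.
\end{lem}

\begin{proof}
The abscissa is always at most $s_0$, by Lemma \ref{l:key} and \eqref{e:conv}. Reverse the computation that led to \eqref{e:laplace}. It shows that $\tilde\chi(s)P(s)$ is, up to an entire function, the Laplace transform of
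\[
\sum_\gamma\int_Uf_\phi\cdot(\chi(a)\psi)\circ\gamma g_t\cdot\zeta_{\gamma,t}^m\dd\Leb,
\qquad \zeta_{\gamma,t}=\frac{e^{-t}}{a}\,\Omega(\overline{e'},A_\gamma e),
\]
where $\overline{e'}$ is computed at $\gamma g_t\omega$. The quantity $\zeta_{\gamma,t}$ is bilinear in $(e,e')$, and $\overline{e'}=e'$ when $e'\in E_{\gamma g_t\omega}$. Since $\Omega$ is non-degenerate on $H$, the sum of $\zeta_{\gamma,t}^m$ over all $e,e'$ in a fixed basis of $V$ is $\gtrsim(e^{-t}N_t(\omega))^m$.

Let $K$ be given by Proposition \ref{p:upper}(2) for $p=m$, and let $K_1=\bigcup_{|t|\leq1}g_tK$. Choose finitely many boxes and non-negative functions $\phi$ and $\psi$, such that the $f_\phi$ have a positive sum on $K_1$, and so do the $\chi(a)\psi$. For real $z$, the sum of the resulting finitely many Laplace transforms is
\[
\gtrsim\int_0^\infty e^{-(z+m)t}\int_{K_1\cap g_{-t}K_1}N_t^m\dd\nu\dd t .
\]
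This is infinite for $z+m<\Lambda(m)$. So one of the series has abscissa $s_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:pole}]
Make the choices of Lemma \ref{l:abscissa}. By Lemma \ref{l:key}, \eqref{e:conv} and \eqref{e:laplace}, for $\Re z>-\delta(m)$ we have
\[
\sum_jq_j(s)\,\hat\rho_{\phi^{(j)}}(z)=\tilde\chi(s)\,c_m(s)\,P(s)+R(z),
\]
where $R$ is holomorphic for $\Re z>-\delta(m+1)$. By Theorem \ref{t:moments}, this half-plane contains $-\delta(m)$. The factor $\tilde\chi(s)c_m(s)$ does not vanish at $s_0>0$.

Since $m$ is even, $P(s)$ is the integral of $a^{-s}$ against a positive measure, on whose support $a$ is bounded below. By Landau's theorem \cite[Ch.~II, \S5]{Wi}, such a function is singular at its abscissa of convergence. So one of the $\hat\rho_{\phi^{(j)}}$ is singular at $-\delta(m)$.
\end{proof}

\section{Recurrence estimates}\label{s:recurrence}

In this section we prove Proposition \ref{p:upper}. We start from the following known result; see \cite[Lemma 7.5]{EM}, \cite[Lemma 2.10]{At} and \cite[\S6]{AG}.

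\begin{thm}[Eskin--Masur, Athreya]\label{t:height}
For every $\epsilon\in(0,1)$ there is $C>0$ with the following property. For every large $\tau$ there are a proper continuous function $W:\MM^{(1)}\to[1,\infty)$ and a constant $b$ such that $W(G\omega)\leq CW(\omega)$ whenever $\|G\|\leq2$, and
\[
\int_{\SO}W(g_\tau k\omega)\dd k\leq Ce^{-(1-\epsilon)\tau}W(\omega)+b .
\]
\end{thm}

For large $\tau$ the function $W$ is $\nu$-integrable. Indeed, the $n$-th iterate of the average of $W$ is at most $2^{-n}W+2b$. By invariance of $\nu$, this gives $\int\min(W,R)\dd\nu\leq2b$ for every $R$.

\begin{lem}\label{l:visits}
For every $\epsilon\in(0,1)$ there are $\tau>0$, $D>1$, a continuous integrable function $W$ and a compact set $K_0\subset\MM^{(1)}$ such that, for all $\omega$, $n$ and $k\geq0$,
\[
\Leb\bigl\{r\in[0,1]:\#\{0\leq j<n:g_{j\tau}u_r\omega\in K_0\}\leq k\bigr\}\leq D^k\,W(\omega)\,e^{-(1-\epsilon)n\tau}.
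\]
\end{lem}

\begin{proof}
For $r\in[0,1]$, the matrix $u_r$ is a lower triangular matrix of norm at most $2$ times the rotation of angle $\arctan r$. Conjugation by $g_\tau$ keeps the first factor of norm at most $2$. Also $g_\tau u_r=u_{e^{2\tau}r}\,g_\tau$. Apply Theorem \ref{t:height} with $\epsilon/2$, and with $\tau$ so large that the constants are absorbed and $q=e^{2\tau}$ is an integer. With $\vartheta=e^{-(1-\epsilon)\tau}$ we obtain
\[
\frac1q\sum_{i=0}^{q-1}W(g_\tau u_{i/q}\omega)\leq\frac\vartheta2W(\omega)+b' .
\]
Let $r=\sum_{j\geq1}i_jq^{-j}$ be uniform in $[0,1]$, so that its digits $i_j$ are independent. Define $\omega_0=\omega$ and $\omega_j=g_\tau u_{i_j/q}\omega_{j-1}$. Then $g_{j\tau}u_r\omega\in u_{[0,1]}\omega_j$. Let $F=\{W\leq2b'/\vartheta\}$ and $D=1+b'/\vartheta$. The sequence
\[
W(\omega_n)\,\vartheta^{-n}D^{-\#\{j<n\,:\,\omega_j\in F\}}
\]
is a supermartingale. Since $W\geq1$, the lemma follows with $K_0=u_{[0,1]}F$.
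\end{proof}

Fix $\epsilon$ and the objects of Lemma \ref{l:visits}. For a set $Z$ write $Z^+=u_{[-1,1]}Z$. Given a compact set $K\supset K_0$ and $0\leq i<j$, let
\[
\EE_{i,j}=\{\omega:g_{i\tau}\omega\in K,\text{ and }g_{l\tau}\omega\notin K\text{ for }i<l<j\}.
\]

\begin{lem}\label{l:decouple}
If $Z$ is compact or equal to $\MM^{(1)}$, then
\[
\int_{Z\cap\EE_{i,j}}N_{i\tau}^p\dd\nu\lesssim e^{-(1-\epsilon)(j-i)\tau}\int_{Z^+\cap g_{-i\tau}K^+}N_{i\tau}^p\dd\nu .
\]
\end{lem}

\begin{proof}
On the left, replace $\omega$ by $\omega^r=u_{re^{-2i\tau}}\omega$ and average over $r\in[0,1]$. We have $g_{i\tau}\omega^r=u_rg_{i\tau}\omega$, so $N_{i\tau}(\omega^r)\leq4N_{i\tau}(\omega)$. If $\omega^r\in Z\cap\EE_{i,j}$ for some $r$, then $\omega\in Z^+\cap g_{-i\tau}K^+$. The measure of the set of such $r$ is bounded by Lemma \ref{l:visits}, applied at $g_{i\tau}\omega\in K^+$ with $n=j-i$ and $k=1$.
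\end{proof}

\begin{proof}[Proof of Proposition \ref{p:upper}]
Put $p'=p-1+\epsilon$.

(1) After enlarging $K$, we may assume that it contains $K_0$ and is invariant under $w$, and that $t=n\tau$. The group $\Gamma$ acts on $V_0=V\cap\ker\pi$ through permutations of $\Sigma$, so it preserves a norm $|\cdot|_0$ on $V_0$. Choose a continuous $\Gamma$-equivariant family of projections $\pr_\omega:V\to V_0$. Over $K$ we have $|v|_\omega\asymp\|\pi v\|_\omega+|\pr_\omega v|_0$ for $v\in E_\omega$. If $\omega'$ and $\omega''=g_r\omega'$ both lie over $K$, with $r\geq0$, then \eqref{e:agy} gives, for $v\in E_{\omega'}$,
\[
|\pr_{\omega''}v-\pr_{\omega'}v|_0=|\pr_{\omega''}(v-\pr_{\omega'}v)|_0\lesssim e^r|v-\pr_{\omega'}v|_{\omega'}\lesssim e^r\|\pi v\|_{\omega'}.
\]
Sum this over consecutive visits to $K$ at multiples of $\tau$. For $\omega\in K\cap g_{-n\tau}K$ and $v\in E_\omega$ we get
\[
|v|_{g_{n\tau}\omega}\lesssim|v|_\omega\sum_{0\leq i<j\leq n}e^{(j-i)\tau}N_{i\tau}(\omega)\,1_{\EE_{i,j}}(\omega).
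\]
Time reversal takes care of the inverse cocycle. By Lemma \ref{l:decouple},
\[
\int_{K\cap g_{-n\tau}K}\hN^p_{n\tau}\dd\nu\lesssim n^{2p}\sum_{0\leq i<j\leq n}e^{p'(j-i)\tau}\int N_{i\tau}^p\dd\nu .
\]
The growth rate is thus at most $\max(\Lambda(p),p')$. Let $\epsilon\to0$.

(2) Choose $\epsilon$ such that $p'<\Lambda(p)$, and take $K=K_0$. Split the orbits according to their last visit to $K$ among the times $0,\tau,\dots,n\tau$. Orbits with no visit have measure $\lesssim e^{-(1-\epsilon)n\tau}$, by integrating Lemma \ref{l:visits}. On $\EE_{i,n+1}$ we have $N_{n\tau}\leq e^{(n-i)\tau}N_{i\tau}$. So Lemma \ref{l:decouple} gives
\[
\int_ZN_{n\tau}^p\dd\nu\lesssim e^{p'n\tau}+\sum_{i=0}^ne^{p'(n-i)\tau}\int_{Z^+\cap g_{-i\tau}K^+}N_{i\tau}^p\dd\nu .
\]
Taking $Z=\MM^{(1)}$, we see that $\int_{g_{-i\tau}K^+}N_{i\tau}^p\dd\nu$ has upper growth rate $\Lambda(p)$. By time reversal this integral equals $\int_{wK^+}N^p_{i\tau}\dd\nu$. Taking next $Z=wK^+$, we obtain (2) for the compact set $(wK^+)^+\cup K^+$.

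(3) Let $\eta>0$. The orbits that visit $K_0$ at most $\eta n$ times among $0,\tau,\dots,(n-1)\tau$ have measure $\lesssim D^{\eta n}e^{-(1-\epsilon)n\tau}$. The others satisfy $N_{n\tau}\leq e^{n\tau-c\eta n}$ by \eqref{e:forni}, where $c>0$ depends only on $K_0$ and $\tau$. Hence
\[
\delta(p)\geq\min\bigl(1-\epsilon-\eta\tau^{-1}\log D,\ pc\eta\tau^{-1}\bigr).
\]
Let $p\to\infty$, then $\eta\to0$, then $\epsilon\to0$.
\end{proof}

\section{Excursions into the cusp}\label{s:excursions}

In this section we prove Proposition \ref{p:lower}. Passing to a subgroup of finite index does not change $\Lambda$. So we assume that $\Gamma$ is torsion free, and it then acts freely on $\tM$.

\subsection{Two cylinders}

For a linear form $\ell$ on a symplectic space $F$, define $\ell^\sharp\in F$ by $\ell=\Omega(\ell^\sharp,\cdot)$. Put $\{\ell,\ell'\}_F=\Omega(\ell^\sharp,\ell'^\sharp)$. An oriented closed curve on $M$ defines a linear form on $V$, which factors through $\pi V$.

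\begin{lem}\label{l:base}
There are $t_0>0$ and an area one surface $\omega_0\in\tM$, with a horizontal cylinder and a vertical cylinder, such that:
\begin{enumerate}
\item the forms $\ell,\ell'$ defined by their core curves $\alpha,\alpha'$ satisfy $\{\ell,\ell'\}_{H_{\omega_0}}\neq0$;
\item the norms $|\cdot|_\pm=|\cdot|_{g_{\pm t_0}\omega_0}$ satisfy $|v|_\pm\leq\frac1{20}e^{2t_0}|v|_\mp$ for $v\in E_{\omega_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
By parts (1) and (3) of Proposition \ref{p:upper}, for large $p$ the integrals of $(e^{-t}\hN_t)^p$ over $K\cap g_{-t}K$ tend to $0$. Take $K$ with $\nu(K)>3/4$. Then for large $t_0$ the open set $O=\{\omega:\hN_{2t_0}(g_{-t_0}\omega)<e^{2t_0}/20\}$ is non-empty.

For any two linearly independent forms $\ell,\ell'$ on $\pi V$ we have
\[
\Omega(x,y)\{\ell,\ell'\}_{H_\omega}=\Omega(x,y)\{\ell,\ell'\}_{\pi V}-\bigl(\ell(x)\ell'(y)-\ell(y)\ell'(x)\bigr).
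\]
The right side is a non-zero polynomial in $(x,y)$, because $\Omega$ has rank at least $4$ while $\ell\wedge\ell'$ has rank $2$. There are countably many curves, and non-parallel cylinders give independent forms. So we can choose $\omega\in O$ such that (1) holds for every pair of non-parallel cylinders of $\omega$. This property is invariant under $\SL$. The directions of cylinders of $\omega$ are dense \cite{M2}. Hence some matrix close to the identity makes one cylinder horizontal and another vertical, while keeping the surface in $O$.
\end{proof}

Let $(x_0,y_0)$ be the periods of $\omega_0$, and write $E_0,H_0$ for $E_{\omega_0},H_{\omega_0}$. Orient $\alpha$ so that $\ell(x_0)>0$.

\subsection{Returns of the horocycle flow}

A \emph{horizontal $\epsilon$-return} is a pair $(\gamma,s)$ with the following properties: $\gamma$ fixes the oriented curve $\alpha$, $s\geq1/\epsilon$, and $\gamma u_s\omega=\omega'$ for some $\omega,\omega'$ in the $\epsilon$-neighborhood of $\omega_0$ in period coordinates. \emph{Vertical} $\epsilon$-returns are defined in the same way, with $\alpha'$ and $\tilde u_s$. In both cases $\|A_\gamma^{\pm1}\|\lesssim s$ by \eqref{e:agy}, with a constant independent of $\epsilon$.

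\begin{lem}\label{l:returns}
There is $c_0>0$ such that, for every small $\epsilon$, there are a compactly supported probability measure $\mu$ on $\mathrm{End}(V)$ and a sequence $S_n\to\infty$ with the following properties.
\begin{enumerate}
\item The form $Q(v,v')=\int\Omega(Lv,v')\dd\mu(L)$ is symmetric, and $Q(v,v)\geq c_0\ell(v)^2$.
\item Let $\mathcal W$ be a neighborhood of a point of $\supp\mu$. There is $c>0$ such that, for large $n$, at least $cS_n^{d-1}$ elements $\gamma$ occur in a horizontal $\epsilon$-return $(\gamma,s)$ with $S_n\leq s\leq2S_n$ and $A_\gamma/s\in\mathcal W$.
\end{enumerate}
The same holds for vertical returns, with a measure $\mu'$ whose form satisfies $Q'(v,v)\leq-c_0\ell'(v)^2$.
\end{lem}

\begin{proof}
Let $l_0$ and $h_0$ be the circumference and the height of the horizontal cylinder of $\omega_0$. Consider the surfaces in $\tM$ of area less than $2$ on which $\alpha$ is the core curve of a horizontal cylinder $C_\omega$, with $0<\ell(x)<2l_0$ and height greater than $h_0/2$. They form an open subset of the hypersurface $\{\ell(y)=0\}$. Let $\NN$ be its quotient by the stabilizer of $\alpha$. The Lebesgue measure of $V\times\ker\ell$ descends to a measure $\mathfrak m$ on $\NN$, which is invariant under $u_s$.

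This measure is finite. To see this, fix $t$ so large that $2l_0e^{-t}<h_0e^t/2$, and consider the map $(k,\omega)\mapsto kg_{-t}\omega$ from $\SO\times\NN$ to $\MM$. Its image lies in $\{a<2\}$, which has finite measure. The preimages of a surface correspond to distinct oriented cylinders on it, each shorter than any of them is high. The core curves of such cylinders cannot cross, so there are boundedly many preimages. The Jacobian is a constant times $\ell(x)$. Thus $\mathfrak m$ is finite on $\{\ell(x)>l_0/2\}$. Since $\ell(x)$ is invariant under $u_s$, we now add the condition $\ell(x)>l_0/2$ to the definition of $\NN$, and $\mathfrak m(\NN)<\infty$.

Let $B$ be a neighborhood of $\omega_0$ in the hypersurface, contained in the $\epsilon$-neighborhood of $\omega_0$ and embedded in $\NN$. We choose it so small that a triangulation of $\omega_0$ by saddle connections persists on $B$. Let $\varphi\geq0$ be the orthogonal projection of $1_B$ on the $u_s$-invariant functions of $L^2(\mathfrak m)$, and let $\varkappa=\|\varphi\|^2=\int_B\varphi\dd\mathfrak m>0$. Give the set
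\[
\{(\omega,s):\omega\in B,\ s\in[S,2S],\ u_s\omega\in B\text{ in }\NN\}
\]
the measure $\dd\mathfrak m\dd s/S$. Its mass tends to $\varkappa$ as $S\to\infty$, by the mean ergodic theorem. For large $S$, each of its points determines a horizontal $\epsilon$-return $(\gamma,s)$. Let $\mu_S$ be the law of $A_\gamma/s$ for the normalized measure, and let $\mu$ be a weak limit of $\mu_{S_n}$ along some sequence $S_n\to\infty$.

We first prove (2). Fix $\gamma$, $s$ and $x$. If $\gamma u_s\omega\in B$, then $x+sy$ lies in the preimage under $A_\gamma$ of a bounded set. It also lies in the hyperplane $\{\ell=\ell(x)\}$. As $A_\gamma$ preserves both $\ell$ and the volume, the set of such $y\in\ker\ell$ has measure $\lesssim s^{1-d}$. So each $\gamma$ contributes $\lesssim S^{1-d}$ to the mass of $\mu_S$. Since $\liminf\mu_{S_n}(\mathcal W)>0$, this gives (2).

We now prove (1). For $v\in V$ and $\omega\in B$, let $\xi_v=f_v\,\Re\omega+f_v^*\,\Im\omega$ be the closed form in the class $v$ whose coefficients are constant on each triangle. These coefficients are $O(|v|)$. If $\gamma u_s\omega=\omega'\in B$, let $\Phi$ be the corresponding affine map from $\omega$ to $\omega'$. It satisfies $\Phi^*\Re\omega'=\Re\omega+s\Im\omega$ and $\Phi^*\Im\omega'=\Im\omega$, and $\Phi^*=A_\gamma^{-1}$ in cohomology. Therefore
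\begin{equation}\label{e:cup}
\Omega(A_\gamma v,v')=\int_M\xi_v\wedge\Phi^*\xi_{v'}=s\int_Mf_v\cdot f_{v'}\circ\Phi\ \mathrm{d\,area}+O(|v||v'|).
\end{equation}
Let $\NN_1$ be the space of pairs formed by a surface in $\NN$ and a point on it. Give it the product of $\mathfrak m$ and the area measure. The flow $u_s$ acts on $\NN_1$ through the affine maps, and preserves this measure. Let $\Pi$ be the orthogonal projection on its invariant functions, and let $F_v=1_Bf_v\in L^2(\NN_1)$. Divide \eqref{e:cup} by $s$, integrate, and apply the mean ergodic theorem on $\NN_1$. We get
\[
Q(v,v')=\varkappa^{-1}\langle\Pi F_v,\Pi F_{v'}\rangle .
\]
In particular $Q$ is symmetric. The function $\Psi=\varphi\cdot1_{C_\omega}$ is invariant, and $\|\Psi\|^2\leq2\varkappa$. The integral of $f_v$ over $C_\omega$ is $\ell(v)$ times the height of $C_\omega$. So $|\langle F_v,\Psi\rangle|\geq|\ell(v)|h_0\varkappa/2$. By the Cauchy--Schwarz inequality, $Q(v,v)\geq h_0^2\ell(v)^2/8$.

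For vertical returns, apply the same argument to $w\omega_0$. Since $w\tilde u_sw^{-1}=u_{-s}$, the sign of $s$ in \eqref{e:cup} is reversed.
\end{proof}

\subsection{Concatenation of returns}

For $\eta>0$ consider the cones
\begin{align*}
\XX&=\R_+\{x_0+ry_0+v:|r|<\eta,\ v\in E_0,\ |v|_+<\eta\},\\
\YY&=\R_+\{y_0+rx_0+v:|r|<\eta,\ v\in E_0,\ |v|_-<\eta\}.
\end{align*}
Fix $\eta$ so small that there is a box $U\ni\omega_0$ over $\XX\times\YY$, and that $\ell(x)\asymp|x|$ on $\XX$. Then $U'=wU$ is a box over $\YY\times(-\XX)$. Until $\epsilon$ is fixed below, implied constants do not depend on it.

Let $(\gamma,s)$ be a horizontal $\epsilon$-return and let $A=A_\gamma$. Denote by $(x,y)$ and $(x',y')$ the periods of $\omega$ and $\omega'$. Then $Ay=y'$, $Ax=x'-sy'$ and $AE_\omega=E_{\omega'}$. In the splitting $V=(\R x_0\oplus\R y_0)\oplus E_0$, this gives
\begin{equation}\label{e:blocks}
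s^{-1}A^{\pm1}=(\pm J)\oplus R_\pm+O(\epsilon),\qquad Jx_0=-y_0,\quad Jy_0=0,
\end{equation}
where $R_\pm$ is the compression of $s^{-1}A^{\pm1}$ to $E_0$. Next, $\gamma u_{se^{-2t_0}}g_{-t_0}\omega=g_{-t_0}\omega'$. By \eqref{e:agy} and Lemma \ref{l:base}(2), for small $\epsilon$ and $v\in E_0$,
\[
|A^{\pm1}v|_-\leq2se^{-2t_0}|v|_-\leq\tfrac s{10}|v|_+ .
\]
Hence $|R_\pm v|_-\leq\frac12|v|_+$. A vertical return $(\gamma',s')$, with $A'=A_{\gamma'}$, satisfies the analogue of \eqref{e:blocks} with $J'y_0=-x_0$ and $J'x_0=0$. It satisfies the same bound with the two norms exchanged. For $\epsilon$ much smaller than $\eta$, we deduce
\begin{equation}\label{e:pingpong}
A\XX\subset-\YY,\qquad A^{-1}\XX\subset\YY,\qquad A'\YY\subset-\XX,\qquad A'^{-1}\YY\subset\XX .
\end{equation}
We also get $|A^{\pm1}x|\asymp s|x|$ on $\XX$ and $|A'^{\pm1}y|\asymp s'|y|$ on $\YY$. The identities
\[
u_s=\tilde u_{1/s}\,g_{\log s}\,w\,\tilde u_{1/s},\qquad\tilde u_s=u_{1/s}\,w^{-1}g_{\log s}\,u_{1/s}
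\]
show that $U'\cap\gamma^{-1}U$ and $U\cap\gamma'^{-1}U'$ are non-empty. So Lemma \ref{l:glue} applies to both intersections.

\begin{lem}\label{l:words}
Let $\epsilon$ be small. Let $\gamma'$ come from a vertical $\epsilon$-return, and $\gamma_1,\dots,\gamma_k$ from horizontal ones. Then $\gamma_k\gamma'\cdots\gamma_1\gamma'\in\Gamma(U,U)$.
\end{lem}

\begin{proof}
Let $\mathbf A$ be the matrix of this word. By \eqref{e:pingpong}, $\mathbf A^{-1}\XX\subset\XX$. Consider the point of $U$ with periods $(\mathbf A^{-1}x_0,y_0)$. By \eqref{e:pingpong} and Lemma \ref{l:glue}, the successive letters send it to $U',U,U',\dots,U$. The time is always positive, since $|\mathbf A^{-1}x|>|x|$ on $\XX$.
\end{proof}

\begin{lem}\label{l:align}
If $\epsilon$ is small, there are $L\in\supp\mu$ and $L'\in\supp\mu'$ such that ${\wedge^2}\pi(LL')$ is not nilpotent.
\end{lem}

\begin{proof}
The elements of both supports are limits of normalized returns. So they preserve $V\cap\ker\pi$ and have the block form \eqref{e:blocks}. Let $L_H$ be the compression of $\pi L$ to $H_0$. It is characterized by $\Omega(L_Hv,v')=\Omega(Lv,v')$ for $v,v'\in H_0$.

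By Lemma \ref{l:returns}(1), on $H_0$ we can write $Q=\sum\ell_i^2$ and $Q'=-\sum\ell_j'^2$, with $\ell_1=\sqrt{c_0}\,\ell$ and $\ell_1'=\sqrt{c_0}\,\ell'$. The means of $L_H$ and $L'_H$ are then $v\mapsto\sum\ell_i(v)\ell_i^\sharp$ and $v\mapsto-\sum\ell_j'(v)\ell_j'^\sharp$. Hence
\[
\iint\tr(L_HL'_H)\dd\mu\dd\mu'=\sum_{i,j}\{\ell_i,\ell'_j\}_{H_0}^2\geq c_1:=c_0^2\{\ell,\ell'\}_{H_0}^2>0 ,
\]
and $c_1$ does not depend on $\epsilon$. Choose $L,L'$ in the supports with $\tr(L_HL_H')\geq c_1$. Then $\pi(LL')$ is $O(\epsilon)$-close to $JJ'\oplus L_HL_H'$, whose norm is $O(1)$. The first block has the eigenvalue $1$, and the second has an eigenvalue of modulus at least $c_1/d$. Eigenvalues are uniformly continuous on bounded sets of matrices. So for small $\epsilon$, the map $\pi(LL')$ has at least two non-zero eigenvalues, counted with multiplicity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
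Fix a small $\epsilon$, and $L,L'$ as in Lemma \ref{l:align}. Split ${\wedge^2}\pi V=F_1\oplus F_0$, so that ${\wedge^2}\pi(LL')$ is invertible on $F_1\neq0$ and nilpotent on $F_0$. Choose a norm on $F_0$ for which the nilpotent part is very small. Then every nearby map preserves the cone $\{|v_0|\leq|v_1|\}$, and multiplies $|v_1|$ on it by at least some $c>0$. So any product of $k$ nearby maps has norm at least $c^k$, after decreasing $c$.

By Lemma \ref{l:returns}, we can fix one vertical return $(\gamma',s')$ with $A'/s'$ close to $L'$. For all large $n$ we can also find a set $\Gamma_n$ of $\gtrsim S_n^{d-1}$ elements, coming from horizontal returns with $s\in[S_n,2S_n]$ and $A_\gamma/s$ close to $L$. For a word $\mathbf w=\gamma_k\gamma'\cdots\gamma_1\gamma'$ with $\gamma_j\in\Gamma_{n_j}$, we then have
\begin{equation}\label{e:wordnorms}
\|A_{\mathbf w}\|\leq C^k\prod_jS_{n_j},\qquad\|{\wedge^2}\pi A_{\mathbf w}\|\geq C^{-k}\prod_jS_{n_j}^2 .
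\end{equation}

We now make the cones $A_\gamma^{-1}\XX$, for $\gamma\in\bigcup\Gamma_n$, pairwise disjoint. Let $\gamma\in\Gamma_n$. Since $A_\gamma$ preserves $\ell$, every $x\in A_\gamma^{-1}\XX$ satisfies $\ell(x)/|x|\asymp1/S_n$. After passing to a sparse subsequence of $(S_n)$, cones with different $n$ are therefore disjoint.

Suppose next that $\gamma_1,\gamma_2\in\Gamma_n$, and that their cones share a unit vector $x$. Let $\omega\in U'$ have periods $(x,-x_0)$. By Lemma \ref{l:glue}, both points $\gamma_ig_{\log S_n}\omega$ lie in $U$. Their periods $(S_nA_{\gamma_i}x,-S_n^{-1}A_{\gamma_i}x_0)$ have both components of norm $\asymp1$. So the two points lie in a fixed compact set, and $\gamma_1\gamma_2^{-1}$ belongs to a fixed finite set. We can thus make the cones disjoint while keeping a fixed proportion of each $\Gamma_n$.

The cone $A_{\mathbf w}^{-1}\XX$ is contained in $A'^{-1}A_{\gamma_1}^{-1}\XX$, so the element $\mathbf w$ determines $\gamma_1$. By induction, distinct words of length $k$ are distinct elements of $\Gamma$. Let $\mathcal I$ be a finite set of indices and let $z\in[p-1,p]$. By Lemma \ref{l:words} and \eqref{e:wordnorms}, for every $k$,
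\[
\sum_{\gamma\in\Gamma(U,U)}n_\gamma^p\|A_\gamma\|^{-d-z}
\geq\Bigl(c_2\sum_{n\in\mathcal I}S_n^{d-1}S_n^{p-d-z}\Bigr)^k
=\Bigl(c_2\sum_{n\in\mathcal I}S_n^{p-1-z}\Bigr)^k,
\]
where $c_2>0$ does not depend on $\mathcal I$, $z$ or $k$. Choose $\mathcal I$ with more than $1/c_2$ elements. Then choose $z>p-1$ so close to $p-1$ that the last bracket exceeds $1$. Letting $k\to\infty$, we see that the series diverges. By Lemma \ref{l:series}, $\Lambda(p)\geq z>p-1$.
\end{proof}

\appendix

\section{Small eigenvalues}\label{s:appendix}

Here we deduce Theorem \ref{t:eigen} from Proposition \ref{p:pole}, by a standard argument with the Casimir operator. See \cite[\S3]{AG} for the background in representation theory.

Let $\mathsf G,\mathsf U,\widetilde{\mathsf U}$ be the derivatives along $g_t,u_s,\tilde u_s$, and put $\mathsf C=(\mathsf G+1)^2+4\mathsf U\widetilde{\mathsf U}$. This operator is essentially self-adjoint on the smooth vectors of $L^2(\MM,\Leb)$, and it commutes with $\SL$. On $\SO$-invariant functions it equals $1-4\Delta$. Its spectrum in $(0,1)$ comes only from the complementary series, which contain $\SO$-invariant vectors. Also, $L^2(\MM,\Leb)$ is a multiple of the representation $L^2(\nu)$. Hence, for $0<\delta<1$, the number $(1-\delta)^2$ is in the spectrum of $\mathsf C$ if and only if $\delta(2-\delta)/4$ is in the spectrum of $\Delta$.

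\begin{proof}[Proof of Theorem \ref{t:eigen}]
Since $\widetilde{\mathsf U}(h\circ g_t)=e^{-2t}(\widetilde{\mathsf U}h)\circ g_t$, all smooth vectors $f,h$ satisfy
\[
\rho_{\mathsf Cf,h}=(\partial_t+1)^2\rho_{f,h}-4e^{-2t}\rho_{\mathsf Uf,\widetilde{\mathsf U}h}.
\]
Apply this to $f_z=((z+1)^2-\mathsf C)^{-1}f$ and take Laplace transforms. For non-real $z$ with $\Re z>0$ we get
\begin{equation}\label{e:resolvent}
\hat\rho_{f,h}(z)=(z+2)\int f_z\,h+\int f_z\,\mathsf Gh+4\hat\rho_{\mathsf Uf_z,\widetilde{\mathsf U}h}(z+2).
\end{equation}
The resolvent commutes with $\mathsf U$. So the right side is holomorphic at every $z$ with $\Re z>-1$ such that $(z+1)^2$ is outside the spectrum of $\mathsf C$. This includes all non-real $z$ with $\Re z>-1$.

Take $f$ and $h=\dv^mT$ from Proposition \ref{p:pole}. By analytic continuation, \eqref{e:resolvent} holds for all non-real $z$ with $\Re z>-\delta(m)$. We have $-\delta(m)\in(-1,0)$ by Theorem \ref{t:moments}. If $(1-\delta(m))^2$ were outside the spectrum of $\mathsf C$, the right side would extend $\hat\rho_{f,h}$ to a neighborhood of $-\delta(m)$. This is excluded by Proposition \ref{p:pole}. So $\lambda(m)\in(0,1/4)$ is in the spectrum of $\Delta$. By the main theorem of \cite{AG} (and Remark 2.4 there for finite covers), it is an isolated eigenvalue, and the spectrum below it consists of finitely many eigenvalues $0=\lambda_0<\dots<\lambda_k$.

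Choose a real $\SO$-invariant $f_0\in C_c^\infty(\MM^{(1)})$ which is not orthogonal to the eigenspace of $\lambda(m)$. Put $f=\prod_{i=0}^k(\Delta-\lambda_i)f_0$. This function is smooth, compactly supported and of zero average. Its spectral measure has an atom at $\lambda(m)$, and is otherwise supported in $[\lambda(m)+\epsilon,\infty)$ for some $\epsilon>0$.

The correlation $\rho_{f,f}(t)$ is the integral of the spherical functions $\varphi_\lambda(g_t)$ against this measure. For $\lambda=\delta(2-\delta)/4$ with $0<\delta<1$, we have $\varphi_\lambda(g_t)\sim c_\delta e^{-\delta t}$ with $c_\delta>0$, and $|\varphi_{\lambda'}|\leq\varphi_\lambda$ for all $\lambda'\geq\lambda$. Therefore $\rho_{f,f}(t)\sim ce^{-\delta(m)t}$ for some $c>0$. It remains to divide $f$ by $\sqrt c$.
\end{proof}

\begin{thebibliography}{EKMZ}

\bibitem[At]{At} Athreya, J. Quantitative recurrence and large deviations for Teichmuller geodesic flow. Geom. Dedicata 119 (2006), 121--140.

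\bibitem[AF]{AF} Athreya, J.; Forni, G. Deviation of ergodic averages for rational polygonal billiards. Duke Math. J. 144 (2008), 285--319.

\bibitem[AEM]{AEM} Avila, A.; Eskin, A.; M\"oller, M. Symplectic and isometric $\SL$-invariant subbundles of the Hodge bundle. J. Reine Angew. Math. 732 (2017), 1--20.

\bibitem[AG]{AG} Avila, A.; Gou\"ezel, S. Small eigenvalues of the Laplacian for algebraic measures in moduli space, and mixing properties of the Teichm\"uller flow. Ann. of Math. (2) 178 (2013), 385--442.

\bibitem[AGY]{AGY} Avila, A.; Gou\"ezel, S.; Yoccoz, J.-C. Exponential mixing for the Teichm\"uller flow. Publ. Math. IH\'ES 104 (2006), 143--211.

\bibitem[AR]{AR} Avila, A.; Resende, M. J. Exponential mixing for the Teichm\"uller flow in the space of quadratic differentials. Comment. Math. Helv. 87 (2012), 589--638.

\bibitem[DOP]{DOP} Dal'Bo, F.; Otal, J.-P.; Peign\'e, M. S\'eries de Poincar\'e des groupes g\'eom\'etriquement finis. Israel J. Math. 118 (2000), 109--124.

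\bibitem[DFG]{DFG} Dyatlov, S.; Faure, F.; Guillarmou, C. Power spectrum of the geodesic flow on hyperbolic manifolds. Anal. PDE 8 (2015), 923--1000.

\bibitem[EKMZ]{EKMZ} Eskin, A.; Kontsevich, M.; M\"oller, M.; Zorich, A. Lower bounds for Lyapunov exponents of flat bundles on curves. Geom. Topol. 22 (2018), 2299--2338.

\bibitem[EM]{EM} Eskin, A.; Masur, H. Asymptotic formulas on flat surfaces. Ergodic Theory Dynam. Systems 21 (2001), 443--478.

\bibitem[EMi]{EMi} Eskin, A.; Mirzakhani, M. Invariant and stationary measures for the $\SL$ action on moduli space. Publ. Math. IH\'ES 127 (2018), 95--324.

\bibitem[EMM]{EMM} Eskin, A.; Mirzakhani, M.; Mohammadi, A. Isolation, equidistribution, and orbit closures for the $\SL$ action on moduli space. Ann. of Math. (2) 182 (2015), 673--721.

\bibitem[FGL]{FGL} Faure, F.; Gou\"ezel, S.; Lanneau, E. Ruelle spectrum of linear pseudo-Anosov maps. J. \'Ec. polytech. Math. 6 (2019), 811--877.

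\bibitem[Fo1]{F1} Forni, G. Deviation of ergodic averages for area-preserving flows on surfaces of higher genus. Ann. of Math. (2) 155 (2002), 1--103.

\bibitem[Fo2]{F2} Forni, G. Ruelle resonances from cohomological equations. arXiv:2007.03116.

\bibitem[Mg]{Mg} Magee, M. On Selberg's eigenvalue conjecture for moduli spaces of abelian differentials. Compos. Math. 155 (2019), 2354--2398.

\bibitem[Ma1]{M1} Masur, H. Interval exchange transformations and measured foliations. Ann. of Math. (2) 115 (1982), 169--200.

\bibitem[Ma2]{M2} Masur, H. Closed trajectories for quadratic differentials with an application to billiards. Duke Math. J. 53 (1986), 307--314.

\bibitem[MW]{MW} Matheus, C.; Weitze-Schmith\"usen, G. Explicit Teichm\"uller curves with complementary series. Bull. Soc. Math. France 141 (2013), 557--602.

\bibitem[Rt]{Rt} Ratner, M. The rate of mixing for geodesic and horocycle flows. Ergodic Theory Dynam. Systems 7 (1987), 267--288.

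\bibitem[Ve]{V} Veech, W. Gauss measures for transformations on the space of interval exchange maps. Ann. of Math. (2) 115 (1982), 201--242.

\bibitem[Wi]{Wi} Widder, D. V. \emph{The Laplace transform}. Princeton University Press, 1941.

\bibitem[Yu]{Yu} Yu, F. Eigenvalues of curvature, Lyapunov exponents and Harder--Narasimhan filtrations. Geom. Topol. 22 (2018), 2253--2298.

\end{thebibliography}

\end{document}
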